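# On the image of ℓ-adic Galois representations for abelian varieties of type I and II of arbitrary relative dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Banaszak, Gajda and Krasoń computed the Galois image for abelian varieties of type I and II of odd relative dimension. We remove the parity condition outside a very small set. Consider the varieties of these types with maximal Hodge group, of given dimension, over all number fields of bounded degree. Among those of logarithmic height at most $T$, all but $T^\kappa$ satisfy the conjectures of Mumford-Tate, Tate and Lang and have large image at every prime $\ell>T^\kappa$. Over a fixed number field we obtain a similar bound for arbitrary Hodge groups. The results are unconditional.

## 1. Introduction

Let $A$ be a geometrically simple abelian variety of dimension $g$ over a number field $F\subset\overline{\mathbb Q}\subset\mathbb C$. Suppose that $D=\mathrm{End}(A_{\overline{\mathbb Q}})\otimes\mathbb Q$ is of type I or II, with center $E$. Write $g=hed$, where $e=[E:\mathbb Q]$ and $d^2=[D:E]$. Let $\rho_\ell$ and $\bar\rho_\ell$ be the representations of $G_F$ on $T_\ell(A)$ and $A[\ell]$, and let $G_\ell^{alg}$ be the Zariski closure of $\rho_\ell(G_F)$. For odd $h$ and $\ell\gg0$, the images were determined in [BGK], and the Mumford-Tate conjecture was deduced.

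The parity of $h$ serves there to exclude proper irreducible subgroups of $Sp_{2h}$. Here we allow every $h$, and exclude such subgroups by finding a small prime whose Frobenius eigenvalues are independent. In section 2 we count degenerate Frobenius elements on curves over finite fields. In section 3 we slice a subvariety of a parameter space into such curves. Section 4 contains a sieve, which we apply to moduli spaces in section 5. The Galois images are computed in section 6, and the conjectures are treated in section 7.

**Definition of class $\mathcal B$.** *An abelian variety $A/F$ is of class $\mathcal B$ if:*

(i) *$A$ is geometrically simple of type I or II, and its endomorphisms are defined over $F$;*

(ii) *its Hodge group $H(A)$ equals its Lefschetz group $L(A)$, the centralizer of $D$ in the symplectic group of a polarization.*

The group $L(A)$ is the Weil restriction of an $E$-form of $Sp_{2h}$, so its Lie algebra is simple over $\mathbb Q$. Class $\mathcal B$ contains the class $\mathcal A$ of [BGK], by Corollary 7.19 there. Condition (ii) is necessary for Theorem A below, by Deligne's inclusion $(G^{alg}_\ell)^\circ\subset MT(A)_{\mathbb Q_\ell}$. We assume neither a principal polarization nor the connectedness of $G_\ell^{alg}$.

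Let $\mathrm{ht}(A)$ be the maximum of $2$ and the stable Faltings height. Call a set of $\overline{\mathbb Q}$-isomorphism classes *sparse* if, for some $\kappa$ and all $T\ge2$, it has at most $T^\kappa$ members with $\mathrm{ht}\le T$. In terms of the exponential height $H=e^T$, this bound is $(\log H)^\kappa$. For comparison, hyperelliptic Jacobians over $\mathbb Q$ supply a positive power of $H$ members of class $\mathcal B$ in every dimension.

**Main results**

Fix $g$ and $r$. There are a sparse set $\mathcal E$ and a constant $\kappa$, depending only on $g$ and $r$, such that Theorems A–D hold for every $A/F$ satisfying

$$A\text{ is of class }\mathcal B,\qquad \dim A=g,\qquad [F:\mathbb Q]\le r,\qquad A\notin\mathcal E.\tag{1.1}$$

**Theorem A** [Theorem 6.5]. *For every $\ell$, the group $G_\ell^{alg}$ is connected and $(G_\ell^{alg})'=L(A)_{\mathbb Q_\ell}$. For $\ell>\mathrm{ht}(A)^\kappa$ this group is $\prod_{\lambda|\ell}R_{E_\lambda/\mathbb Q_\ell}(Sp_{2h})$.*

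**Theorem B** [Theorem 6.4]. *For every $\ell>\mathrm{ht}(A)^\kappa$,*
$$\bar\rho_\ell(G_F')=Sp_{2h}(\mathcal O_E/\ell\mathcal O_E),\qquad \rho_\ell(\overline{G_F'})=Sp_{2h}(\mathcal O_E\otimes\mathbb Z_\ell),$$
*where $\overline{G_F'}$ is the closure of the commutator subgroup.*

**Theorem C** [Theorem 7.1]. *The Mumford-Tate and Lang conjectures hold for $A$, and the Tate conjecture holds for all its powers. For every $\ell$, the group $\rho_\ell(G_F)$ is open in $MT(A)(\mathbb Q_\ell)$.*

These rest on the following statement, which replaces a use of the Generalized Riemann Hypothesis.

**Theorem D** [Theorem 5.6]. *Over an extension of $F$ of degree bounded in terms of $g$, the variety $A$ has a prime of full relative rank (Definition 5.5) and of norm at most $\mathrm{ht}(A)^\kappa$.*

Over a fixed field the method applies to all Albert types.

**Theorem E** [Theorem 7.2]. *Fix $F$ and $g$. Among the $g$-dimensional abelian varieties over $F$ with connected $G_\ell^{alg}$ and with $\mathrm{Lie}\,H(A)$ simple over $\mathbb Q$, those violating the Mumford-Tate conjecture form a sparse set.*

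Theorem 7.2 also has a version with no condition on $H(A)$. We do not prove that the exceptional sets are finite. The Mumford-Tate conjecture predicts that Theorems A, C and E have no exceptions.

For class $\mathcal B$, the conjecture is proved in the literature when $h$ is odd or $h=2$, when $E=\mathbb Q$ and $h$ avoids a set beginning $4,10,16,32$, and under conditions on bad reduction; see [BGK], [Pi], [Va], [HR], [GH]. In a family with a base of arbitrary dimension, the fibers with small Galois image form a thin set, of density zero if the base is rational [No], [Z2]. Over a curve the fibers of bounded degree with non-open image are finite in number [CT]. Polynomial thresholds for $\ell$ are given in [BL] and [Z1], in terms of an auxiliary prime or under GRH.

A polylogarithmic bound for the non-simple fibers of a pencil was obtained with the larger sieve in [EEHK]. Section 4 uses Walsh's idea [Wa] that a set occupying few residue classes lies essentially on a hypersurface of polylogarithmic degree. To repeat that step on the hypersurface, we need estimates which are uniform over subvarieties of growing degree and unknown monodromy. Sections 2 and 3 supply them. Section 6 follows [Z1] in combining the theorems of Masser-Wüstholz and Larsen-Pink.

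## 2. Frobenius elements on curves over finite fields

For a semisimple matrix $\gamma\in GL_N$ in characteristic zero, let $S(\gamma)$ be the Zariski closure of the group it generates. In an eigenbasis, $S(\gamma)$ consists of the diagonal matrices satisfying all multiplicative relations among the eigenvalues of $\gamma$.

**Definition 2.1.** Let $M\subset GL_N$ be a connected semisimple group normalized by $\gamma$. We call $\gamma$ *$M$-generic* if $S(\gamma)$ contains the connected centralizer $Z_M(\gamma)^\circ$.

The next lemma goes back to Serre, cf. [Z1, §2.4].

**Lemma 2.2.** *There is $m=m(N)$ with the following property. If $\alpha_1,\dots,\alpha_N$ are the Frobenius eigenvalues of an abelian variety over a prime field $\mathbb F_p$, then the group $\{a\in\mathbb Z^N:\alpha^a=1\}$ is generated by elements of*
$$\Omega=\{a\in\mathbb Z^N:\ |a_i|\le m,\ \textstyle\sum a_i=0\}.$$

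*Proof.* Every archimedean absolute value of $\alpha^a$ is $p^{\sum a_i/2}$. So $\alpha^a$ can be a unit only if $\sum a_i=0$, and it is then a root of unity. It is a unit exactly when $\sum a_iv(\alpha_i)=0$ for all $v|p$ in the splitting field. The integers $v(\alpha_i)$ lie in $[0,N!]$, so these equations define one of finitely many lattices. The group of relations has bounded index in that lattice, since the splitting field has boundedly many roots of unity. Hence only finitely many groups of relations occur. ∎

We also need a form of Weyl's integration formula for a coset.

**Lemma 2.3.** *Let $\mathcal K\subset U(N)$ be a connected compact group normalized by $\gamma\in U(N)$, and let $S$ be a maximal torus of $Z_{\mathcal K}(\gamma)$. Then every element of $\mathcal K\gamma$ is $\mathcal K$-conjugate to an element of $S\gamma$. If $\varphi\ge0$ is a continuous $\mathcal K$-invariant function on $\mathcal K\gamma$, then, for the probability Haar measures,*
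$$\int_{\mathcal K}\varphi(k\gamma)\,dk\le 2^{N^2}\int_S\varphi(s\gamma)\,ds.$$

*Proof.* The map $\mathcal K/S\times S\to\mathcal K\gamma$, $(k,s)\mapsto ks\gamma k^{-1}$, joins compact connected oriented manifolds of equal dimension. Its Jacobian is
$$j(s)=\det\bigl(1-\mathrm{Ad}(s\gamma)\mid \mathrm{Lie}\,\mathcal K/\mathrm{Lie}\,S\bigr).$$
As $\mathrm{Ad}(s\gamma)$ is orthogonal, $0\le j(s)\le2^{N^2}$. The vectors of $\mathrm{Lie}\,\mathcal K$ fixed by both $S$ and $\gamma$ are those of $\mathrm{Lie}\,S$, so $j$ is not identically zero. The degree $\nu$ of the map is therefore a positive integer. Hence the map is surjective, and $\nu\int_{\mathcal K}\varphi(k\gamma)\,dk=\int_S\varphi(s\gamma)j(s)\,ds$. ∎

Until section 6, monodromy groups act on $3$-adic Tate modules. Let $\mathcal X$ be an abelian scheme of relative dimension $N/2$ over a smooth curve $C/\mathbb F_p$. For $y\in C(\mathbb F_p)$, let $\pi_y$ be the Frobenius of $\mathcal X_y$, and let $M_y$ be the identity component of the Zariski closure of the geometric monodromy based at $y$. The group $M_y$ is semisimple [D2, 1.3.9, 3.4.1]. Call $y$ *degenerate* if $\pi_y$ is not $M_y$-generic.

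The following is a quantitative use of Deligne's equidistribution theorem, cf. [KS, Ch. 9]. Its constants do not depend on the monodromy.

**Proposition 2.4.** *Suppose that $C$ is finite étale of degree at most $B$ over the complement of at most $B$ geometric points in $\mathbb A^1$, and that $p>\max(3^N,B)$. Then $C(\mathbb F_p)$ has $O_N(B^2p^{1-\delta})$ degenerate points, where $\delta=1/(2N^2+2)$.*

*Proof.* For $\sigma\in GL_N(\mathbb F_3)$, let $C_\sigma\to C$ parametrize the isomorphisms of $\mathcal X[3]$ with the étale group $\mathbb F_3^N$ on which Frobenius acts by $\sigma$. Every $y\in C(\mathbb F_p)$ lifts to a rational point of some $C_\sigma$, with the same $M_y$, and the component containing this lift is geometrically connected. These covers of the punctured line are tame, by the assumption on $p$, and their total degree is $O_N(B)$.

We may therefore assume that $C$ is geometrically connected, tame of degree $B'$, and has trivial geometric monodromy modulo $3$. We must prove the bound $O_N(B'Bp^{1-\delta})$.

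The eigenvalues of a matrix congruent to $1$ modulo $3$ generate a torsion-free group, so its powers have connected Zariski closure. Hence the Zariski closure $M$ of the geometric monodromy is connected.

Fix $\overline{\mathbb Q}_3\cong\mathbb C$ and a base point $y_0\in C(\mathbb F_p)$. Put $\gamma_y=p^{-1/2}\pi_y$ and $\gamma=\gamma_{y_0}$. After transport to $y_0$, all $\gamma_y$ lie in $M\gamma$. They are semisimple with eigenvalues of modulus $1$. Choose a maximal compact subgroup of $M\cdot S(\gamma)$ containing $\gamma$; we may suppose it lies in $U(N)$. Its intersection $\mathcal K$ with $M$ is maximal compact in $M$. Since $M\cdot S(\gamma)/M$ is commutative, every $\gamma_y$ is conjugate under $M\cdot S(\gamma)$ to an element of $\mathcal K\gamma$. By Lemma 2.3 it is conjugate to some $s_y\gamma$ with $s_y\in S$.

A representation $R$ of $PGL_N$ defines a tame sheaf on $C$, pure of weight zero. Its $H^1_c$ has dimension at most $B'B\dim R$, by the Euler characteristic formula. The trace formula and [D2, 3.3.1] give
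$$\Bigl|\sum_{y\in C(\mathbb F_p)}\mathrm{tr}\,R(\gamma_y)-p\int_{\mathcal K}\mathrm{tr}\,R(k\gamma)\,dk\Bigr|\le B'B\sqrt p\,\dim R,\tag{2.5}$$
because the integral is the trace of $\gamma$ on $R^M$.

For $J\ge1$ put $f_J(z)=J^{-2}\sum_{0\le i,j<J}z^{i-j}$. On the unit circle $0\le f_J\le1$, the mean of $f_J$ is $1/J$, and $f_J(1)=1$. For a matrix with eigenvalues $z=(z_1,\dots,z_N)$ put
$$\Phi=\sum_{a\in\Omega}f_J(z^a).$$
Then $\Phi=\sum c_R\,\mathrm{tr}\,R$, where $R$ runs over the irreducible representations of $PGL_N$ with highest weight in $[-mJ,mJ]^N$. Orthogonality of characters gives $|c_R|\le|\Omega|$. Weyl's dimension formula then gives $\sum|c_R|\dim R=O_N(J^{N^2})$.

Diagonalize $S$ and $\gamma$ simultaneously, with characters $\chi_i$ and eigenvalues $u_i$. The terms of $\Phi$ with $\chi^a=1$ contribute a constant $\Phi_0\in[0,|\Omega|]$ on $S\gamma$. Put $\varphi=\Phi-\Phi_0$, so that
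$$\varphi(s\gamma)=\sum_{a\in\Omega,\ \chi^a\ne1}f_J\bigl(\chi^a(s)u^a\bigr).$$
By Lemma 2.3, $\varphi$ is nonnegative on $\mathcal K\gamma$ and has mean $O_N(1/J)$.

Suppose that $\varphi(s_y\gamma)<1$. Then every relation $a\in\Omega$ among the eigenvalues of $\pi=p^{1/2}s_y\gamma$ satisfies $\chi^a=1$. By Lemma 2.2, $S\subset S(\pi)$. Thus $S$ is central in $Z_{\mathcal K}(\pi)$. It is also a maximal torus of that group, because a torus containing $S$ and commuting with $\pi$ commutes with $\gamma$. Hence $Z_{\mathcal K}(\pi)^\circ=S$, and complexification shows that $\pi$ is $M$-generic.

So $\varphi(\gamma_y)\ge1$ at each degenerate point. By (2.5), the number of these points is
$$O_N\bigl(p/J+J^{N^2}B'B\sqrt p\bigr).$$
Take $J=\lceil p^\delta\rceil$. ∎

## 3. Some remarks on subvarieties of moderate size

In sections 3 and 4 we fix a closed subvariety $U\subset\mathbb A^n_{\mathbb Q}$ and an abelian scheme $\mathcal X/U$ of relative dimension $N/2$. Choose $N_0$ such that $\mathcal X$ extends to the closure of $U$ in $\mathbb A^n_{\mathbb Z[1/N_0]}$.

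Let $T\ge2$. A quantity is *moderate* if it is at most $T^\kappa$, with $\kappa$ depending only on the fixed data. The value of $\kappa$ will increase a bounded number of times. An integer polynomial is moderate if its degree and the logarithms of the absolute values of its coefficients are. A subvariety of affine space is moderate if its degree and logarithmic height are.

We use the following consequences of the arithmetic Bézout theorem and of the standard height inequalities [KPS, §§1–2]. Irreducibility is meant over $\mathbb Q$.

(a) The zero set of a moderate polynomial on a moderate variety has a moderate number of irreducible components, all moderate.

(b) The closure of a coordinate projection of a moderate variety is moderate. A moderate hypersurface has a moderate equation.

(c) Factors and discriminants of moderate polynomials are moderate.

**Lemma 3.1.** *Let $Z\subset U$ be irreducible and moderate, of dimension $s\ge1$. There are moderate integral linear forms $t=(t_1,\dots,t_s)$, algebraically independent on $Z$, and a moderate polynomial $\Delta\in N_0\mathbb Z[t]$ such that:*

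(i) *$\Delta$ is squarefree in $\mathbb Q[t]$, and as a polynomial in $t_s$ it has positive degree and constant leading coefficient;*

(ii) *the subring $\mathbb Z[x_1,\dots,x_n,1/\Delta]$ of $\mathbb Q(Z)$ is finite étale of moderate degree over $\mathbb Z[t,1/\Delta]$.*

*Proof.* First take for $t$ a set of $s$ coordinates which are algebraically independent on $Z$. By (b), each $x_j$ satisfies a moderate irreducible equation $F_j(t,x_j)=0$. Multiply $N_0t_s$ by the leading coefficients and discriminants of all the $F_j(t,u)$ with respect to $u$, and remove repeated nonconstant factors. This defines $\Delta$. A substitution $t_i\mapsto t_i+c_it_s$ for $i<s$, with suitable integers $0\le c_i\le\deg\Delta$, gives (i).

The algebra $\mathbb Z[t,1/\Delta][u_1,\dots,u_n]/(F_j(t,u_j))_j$ is finite étale over $\mathbb Z[t,1/\Delta]$, hence a product of normal domains. The ring in (ii) is its quotient by a prime lying over $(0)$, so it is one of the factors. ∎

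Let $\mathcal Y$ be the spectrum of the ring in (ii). It carries the abelian scheme $\mathcal X$, and $Y=\mathcal Y_{\mathbb Q}$ is a smooth open subset of $Z$. Write $t'=(t_1,\dots,t_{s-1})$. Let $\Theta(t')$ be the product of the leading coefficient and the discriminant of $\Delta$ with respect to $t_s$. It is nonzero and moderate. Choose a moderate bound $B$ for $\deg\Delta$ and for the degree in (ii).

For $x\in Y(\mathbb Q)$, let $M(Y,x)\subset GL(H_1(\mathcal X_x(\mathbb C),\mathbb Q))$ be the identity component of the Zariski closure of the monodromy of $Y(\mathbb C)$. Call $p>\max(3^N,B)$ *admissible* for $x$ if $x$ is $p$-integral and $\Delta(t(x))\Theta(t'(x))$ is a $p$-adic unit.

**Lemma 3.2.** *Let $p$ be admissible for $x$, and let $y\in\mathcal Y(\mathbb F_p)$ be the reduction of $x$. Let $C$ be the fiber through $y$ of $t':\mathcal Y_{\mathbb F_p}\to\mathbb A^{s-1}$. Then specialization identifies $M(Y,x)_{\mathbb Q_3}$ with the group $M_y$ of the curve $C$.*

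*Proof.* Put $a=t'(x)$ and $W=\mathbb C^s\setminus\{\Delta=0\}$, and let $\Lambda\subset W$ be the fiber over $a$. We claim that $\pi_1(\Lambda)\to\pi_1(W)$ is surjective.

By Lemma 3.1(i), the projection $W\to\mathbb C^{s-1}$ has a continuous section, obtained by taking $t_s$ real and large. Over $\{\Theta\neq0\}$ the projection is a locally trivial fibration $W_0\to\{\Theta\ne0\}$. So $\pi_1(W_0)$ is generated by $\pi_1(\Lambda)$ and by loops in the section. The latter are contractible in $W$, and $\pi_1(W_0)$ surjects onto $\pi_1(W)$. This proves the claim. It follows that the curve $t'=a$ in $Y(\mathbb C)$ has the same monodromy at $x$ as $Y(\mathbb C)$.

Let $\mathcal O$ be a strict henselization of $\mathbb Z_{(p)}$. Since $\Theta(a)$ is a unit, $\Lambda$ has a model $\Lambda_{\mathcal O}$ which is the complement in $\mathbb P^1_{\mathcal O}$ of a divisor finite étale over $\mathcal O$. By [SGA1, XIII, §2], the prime-to-$p$ fundamental groups of both geometric fibers map isomorphically onto that of $\Lambda_{\mathcal O}$.

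Restrict the covers $\mathcal X[3^j]\to\mathcal Y\to\mathrm{Spec}\,\mathbb Z[t,1/\Delta]$ to $\Lambda_{\mathcal O}$. The groups of their Galois closures embed in $GL_N(\mathbb Z/3^j)\wr\mathfrak S_B$, which has order prime to $p$. So the monodromy groups on the two geometric fibers coincide, and so do the stabilizers of the sheet through $x$. ∎

## 4. A sieve for rational points in a family of abelian varieties

Fix a set of primes $\mathcal P$ such that
$$\sum_{p\in\mathcal P,\ P<p\le2P}\log p\gg P\quad\text{for all large }P.\tag{4.1}$$
The primes which split completely in a given number field form such a set. The height of $x\in\mathbb Q^n$ means the logarithmic height of $(1:x_1:\dots:x_n)$.

Call $x\in Y(\mathbb Q)$ *good on $Y$* if there is a moderate prime $p\in\mathcal P$, $p>3$, at which $\mathcal X_x$ has good reduction and $M(Y,x)$-generic Frobenius.

**Proposition 4.2.** *Let $Z$ and $Y$ be as in section 3. There is a moderate polynomial $f$, not identically zero on $Z$, such that every $x\in Z(\mathbb Q)$ of height at most $T$ with $f(x)\ne0$ lies in $Y$ and is good on $Y$.*

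*Proof.* Let $P>\max(3^N,B)$ be a parameter. For $P<p\le 2P$, let $R_p\subset\mathbb F_p^s$ be the image under $t$ of the points of $\mathcal Y(\mathbb F_p)$ which are degenerate on their fiber of $t'$. Proposition 2.4, applied to the $p^{s-1}$ fibers, gives $|R_p|\ll B^2p^{s-\delta}$.

Put $\eta=\delta/(2s+2)$ and $k=\lceil P^{1-\eta}\rceil$. There are $2^{k^{s+1}}$ polynomials in $t$ with degree less than $k$ in each variable and integer coefficients in $[0,2^k)$. The number of possible systems of values modulo $p$ on all the sets $R_p$ is
$$\prod_{P<p\le2P}p^{|R_p|}=\exp\bigl(O(B^2P^{s+1-\delta})\bigr).$$
Now $k^{s+1}\ge P^{s+1-\delta/2}$. So if $P^{\delta/2}$ exceeds a large multiple of $B^2$, two of the polynomials have the same values. Their difference $f_0\neq0$ vanishes modulo $p$ on every $R_p$.

Let $x\in Z(\mathbb Q)$ have height at most $T$ and common denominator $b$, and suppose that $\Delta\Theta$ does not vanish at $x$. There is a moderate $T_1$, independent of $P$ and $x$, with two properties:

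- the integer $I=b^{sk}f_0(t(x))$ satisfies $|I|\le e^{kT_1}$;
- the sum of $\log p$ over the inadmissible primes $p>P$ is at most $T_1$.

Suppose that no admissible $p\in\mathcal P\cap(P,2P]$ has $M(Y,x)$-generic Frobenius. By Lemma 3.2, $t(x)$ reduces into $R_p$ for each such prime, so all of them divide $I$. By (4.1), the logarithm of their product is at least $cP-T_1$, for a constant $c>0$. This exceeds $kT_1$ once $P^\eta$ exceeds a large multiple of $T_1$, and then $I=0$.

A moderate $P$ meets all these requirements. Take $f=\Delta\Theta f_0$, regarded as a polynomial in $x$. ∎

**Theorem 4.3.** *There is a moderate number of smooth, geometrically irreducible, locally closed subvarieties $Y\subset U$ such that every $x\in U(\mathbb Q)$ of height at most $T$ is good on one of them.*

*Proof.* Start with the irreducible components of $U$. If $Z$ has positive dimension, apply Proposition 4.2, retain $Y$, and continue with the components of $Z\cap\{f=0\}$. By (a), these are moderate in size and in number. The dimension drops each time, so there are at most $n$ rounds.

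If $Z$ is a rational point $x$ of height at most $T$, put $Y=Z$. Then $M(Y,x)$ is trivial, and (4.1) supplies a moderate prime of $\mathcal P$ dividing neither $6N_0$ nor the denominator of $x$.

Finally discard the $Y$ without rational points. The others are smooth, irreducible and have a rational point, so they are geometrically irreducible. ∎

## 5. Frobenius tori of abelian varieties of type I and II

Fix $g$, $r$ and a set $\mathcal P$ satisfying (4.1). Until Definition 5.5, $A/F$ is any abelian variety of dimension $g$ with $[F:\mathbb Q]\le r$ and $\mathrm{ht}(A)\le T$.

Let $\mathcal M/\mathbb Q$ be the fine moduli scheme of principally polarized abelian varieties of dimension $8g$ with a basis of the $3$-torsion. Cover it by finitely many affine open sets, each with fixed coordinates.

By Zarhin's trick, $A_1=(A\times A^\vee)^4$ has a principal polarization over $F$. It defines a point $z\in\mathcal M(F_3)$, where $F_3=F(A_1[3])$. The residue field $K\subset F_3$ of $z$ has bounded degree $r'$. The Faltings height of $A_1$ is eight times that of $A$. By the comparison of Faltings and moduli heights ([Fa, §3], [Pa]), the coordinates of $z$ have height $O(T)$.

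For each of the affine sets $\mathcal M'$ and each possible $r'$, let $U$ be the reduced affine variety of triples $(Q,c,\xi)$ such that:

- $Q(u)$ is a monic polynomial of degree $r'$, and $c\cdot\mathrm{disc}\,Q=1$;
- $\xi$ is a tuple of polynomials in $u$ of degree less than $r'$, satisfying the equations of $\mathcal M'$ modulo $Q$.

The equation $Q(u)=0$ defines a finite étale cover $\widetilde U\to U$, and $\xi$ defines a morphism $\widetilde U\to\mathcal M$. Let $\mathcal X/U$ be the Weil restriction of the pullback of the universal abelian scheme.

**Lemma 5.1.** *For one of these finitely many $U$, there is $x\in U(\mathbb Q)$ of height $O(T)$ such that $\widetilde U_x\to\mathcal M$ is the point $\mathrm{Spec}\,K\to\mathcal M$.*

*Proof.* A linear combination $\theta$ of the coordinates of $z$, with bounded integer coefficients, generates $K$. Take for $Q$ its minimal polynomial, and write the coordinates of $z$ in the basis $1,\theta,\dots,\theta^{r'-1}$. By Cramer's rule, the coefficients are fixed rational functions of the conjugates of $\theta$ and of those coordinates. So they have height $O(T)$. ∎

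Apply Theorem 4.3 to each $U$, with a constant multiple of $T$. For every $A/F$ choose $z$ and $x$ as above, a variety $Y$ on which $x$ is good, and a prime $p$ showing this.

Put $X=\mathcal X_x$. Then $H_1(X(\mathbb C),\mathbb Q)$ is a direct sum indexed by the embeddings of $K$. The summand for the given embedding is $H_1(A_1(\mathbb C),\mathbb Q)$. The Lie algebras
$$\mathfrak m=\mathrm{Lie}\,M(Y,x),\qquad\mathfrak x=\mathrm{Lie}\,MT(X)$$
preserve each summand. Write $\mathrm{pr}$ for restriction to the summand of $A_1$. Thus $\mathrm{pr}(\mathfrak x)=\mathbb Q\oplus\mathfrak h$, where $\mathfrak h=\mathrm{Lie}\,H(A)$ acts diagonally.

We say that $A/F$ is *$T$-exceptional* if $\mathrm{pr}(\mathfrak m)=0$.

**Lemma 5.2.** *The $T$-exceptional varieties lie in a moderate number of $\overline{\mathbb Q}$-isomorphism classes.*

*Proof.* Consider the connected component of $(Y\times_U\widetilde U)(\mathbb C)$ through the point given by $x$ and the embedding of $K$. If $\mathrm{pr}(\mathfrak m)=0$, the universal family has finite monodromy on this component. Its map to $\mathcal M$ is then constant, with value $z$. Each $Y$ gives at most $r'$ components. Hence there is a moderate number of possible $z$, and so of possible isogeny classes of $A$.

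Two of our varieties in one isogeny class are isogenous over a field of bounded degree [Si]. By [MW1, Theorem II], there is then an isogeny of moderate degree between them. Finally, $A(\overline{\mathbb Q})$ has at most $j^{4g^2}$ subgroups of order $j$. ∎

Choose a place of $\overline{\mathbb Q}$ above $p$, and let $\pi$ be the corresponding Frobenius on $V_3(X)$. Let $w$ be the prime of $F_3$ below this place. It has moderate norm, and $A$ has good reduction at $w$. Write $\pi_w$ for its Frobenius. A bar over a Lie algebra will denote extension of scalars to $\overline{\mathbb Q}_3$.

**Lemma 5.3.** *The intersection $\mathfrak n=\mathfrak m\cap\mathfrak x$ is an ideal of $\mathfrak x$, the algebra $\bar{\mathfrak n}$ is stable under $\pi$, and*
$$\mathrm{pr}(\bar{\mathfrak n}^{\pi})\subset\mathrm{Lie}\,S(\pi_w).\tag{5.4}$$
*If $\mathfrak h$ is simple and $A/F$ is not $T$-exceptional, then $\mathrm{pr}(\mathfrak n)=\mathfrak h$.*

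*Proof.* The group $M(Y,x)$ is semisimple and normal in the generic Mumford-Tate group of $Y$, which contains $MT(X)$; see [D1, 4.2] and [An, Theorem 1]. So $\mathfrak n$ is an ideal of $\mathfrak x$.

Hodge classes on $X$ are absolute Hodge [D3]. Hence the Galois group normalizes $MT(X)_{\mathbb Q_3}$, and an open subgroup maps into it. The Galois group also normalizes the geometric monodromy. Thus $\bar{\mathfrak n}$ is stable under $\pi$, and genericity gives
$$\bar{\mathfrak m}^\pi\subset\mathrm{Lie}\,S(\pi)\subset\bar{\mathfrak x}.$$
It follows that $\bar{\mathfrak m}^\pi=\bar{\mathfrak n}^\pi$. A power of $\pi$ preserves all the summands and acts on that of $A_1$ as a power of $\pi_w$. This proves (5.4).

A semisimple automorphism of a semisimple Lie algebra preserves a Borel subalgebra and a Cartan subalgebra in it [St1, 7.5]. It therefore permutes the fundamental coweights and fixes their sum, which lies in no proper ideal. So $\mathrm{pr}(\mathfrak m)\ne0$ implies $\mathrm{pr}(\bar{\mathfrak m}^\pi)\ne0$. Then $\mathrm{pr}(\mathfrak n)$ is a nonzero ideal of $\mathbb Q\oplus\mathfrak h$ consisting of traceless elements. If $\mathfrak h$ is simple, this ideal is $\mathfrak h$. ∎

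Now let $A$ satisfy condition (i) of class $\mathcal B$. Then
$$V_\ell(A)\otimes\overline{\mathbb Q}_\ell=\bigoplus_{\tau:E\to\overline{\mathbb Q}_\ell}V_\tau^{\oplus d},$$
where $V_\tau$ has dimension $2h$ and carries a nondegenerate alternating form with cyclotomic multiplier [Ch], [BGK, §§4–5]. At a prime $w\nmid\ell$ of good reduction and norm $q$, the characteristic polynomial of Frobenius on $V_\tau$ is $\tau(P_w)$, where $P_w\in\mathcal O_E[u]$ is independent of $\ell$ and $\tau$ [Ri, Ch. II]. Write its roots as $\alpha_1,\dots,\alpha_h,q/\alpha_1,\dots,q/\alpha_h$.

**Definition 5.5.** The prime $w$ has *full relative rank* if the numbers $\beta_i=\alpha_i^2/q$, $1\le i\le h$, are multiplicatively independent.

Relations between eigenvalues belonging to different $\tau$ are allowed. This is what lets the field $F$ vary, since we need no small primes that split in $F$.

**Theorem 5.6.** *There are a sparse set $\mathcal E$ and a constant $\kappa$, depending only on $g$ and $r$, such that every $A/F$ satisfying (1.1) has a prime of $F_3$ of full relative rank and norm at most $\mathrm{ht}(A)^\kappa$.*

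*Proof.* Take for $\mathcal P$ the set of all primes. Let $\mathcal E$ be the union, over $T=2,4,8,\dots$, of the classes of $T$-exceptional varieties with $T/2<\mathrm{ht}\le T$. It is sparse by Lemma 5.2.

Let $A/F$ satisfy (1.1), and take the power $T$ of $2$ with $T/2<\mathrm{ht}(A)\le T$. By Lemma 5.3, $\mathrm{pr}(\bar{\mathfrak n})=\bigoplus_\tau\mathfrak{sp}(V_\tau)$. So each $\mathfrak{sp}(V_\tau)$ is identified with a simple factor of the reductive algebra $\bar{\mathfrak n}$.

As above, $\pi$ permutes a system of fundamental coweights of $[\bar{\mathfrak n},\bar{\mathfrak n}]$. The diagram $C_h$ has no nontrivial automorphisms. Hence each $\pi$-orbit contains at most one fundamental coweight of the factor $\mathfrak{sp}(V_\tau)$. Summing over orbits, we see that the image of $\bar{\mathfrak n}^\pi$ in $\mathfrak{sp}(V_\tau)$ contains a Cartan subalgebra.

By (5.4), the image of $S(\pi_w)$ in $PGSp(V_\tau)$ has dimension $h$. The $\beta_i$ are the values at $\pi_w$ of $h$ linearly independent roots, so they are multiplicatively independent. The norm of $w$ is moderate, and $T\le \mathrm{ht}(A)^2$. ∎

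## 6. Computation of the Galois images

We use two published theorems.

**Theorem 6.1** (Masser-Wüstholz [MW2], cf. [Z1, §2.3]). *There is $\gamma_0=\gamma_0(g)$ such that the following holds for an abelian variety $A$ of dimension $g$ over a number field $F'$ and a prime $\ell>\max(\mathrm{ht}(A),[F':\mathbb Q])^{\gamma_0}$. The $G_{F'}$-module $A[\ell]$ is semisimple, its commutant is $\mathrm{End}_{F'}(A)\otimes\mathbb F_\ell$, and this algebra is semisimple.*

**Theorem 6.2** (a special case of Larsen-Pink [LP2, Theorem 0.5]). *There is $m_1=m_1(h)$ such that, for $\ell\geq5$, every finite subgroup of $PGSp_{2h}(\overline{\mathbb F}_\ell)$ has one of the following properties:*

(i) *it lies in the image of a proper closed subgroup of $Sp_{2h}$ which contains $\pm1$ and is defined by equations of degree at most $m_1$;*

(ii) *it is conjugate to a group between $PSp_{2h}(\mathbb F)$ and $PGSp_{2h}(\mathbb F)$, for a finite field $\mathbb F\subset\overline{\mathbb F}_\ell$.*

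**Proposition 6.3.** *There is $\gamma=\gamma(g)$ with the following property. Let $A/F$ satisfy condition (i) of class $\mathcal B$, and suppose that $F$ has a prime $w$ of full relative rank and norm $q$. Then for $\ell>\max(\mathrm{ht}(A),[F:\mathbb Q],q)^\gamma$,*
$$\bar\rho_\ell(G_F')=Sp_{2h}(\mathcal O_E/\ell\mathcal O_E),\qquad \rho_\ell(\overline{G_F'})=Sp_{2h}(\mathcal O_E\otimes\mathbb Z_\ell).$$

*Proof.* Here "bounded" means bounded in terms of $g$. We take $\gamma$ so large that Theorem 6.1 applies to all the extensions of $F$ of bounded degree which occur below.

Since $\mathrm{End}(A)\otimes\mathbb F_\ell$ is semisimple, $\ell$ is unramified in $E$ and $\mathrm{End}(A)\otimes\mathbb Z_\ell\cong\prod_{\lambda|\ell}M_d(\mathcal O_\lambda)$. Thus $T_\ell(A)=\bigoplus T_\lambda^{\oplus d}$, with $T_\lambda$ free of rank $2h$ over $\mathcal O_\lambda$. By Theorem 6.1, $T_\lambda/\lambda T_\lambda$ is irreducible. So $T_\lambda$ is homothetic to its dual for the alternating form, and we scale the form to be perfect.

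Each homomorphism $\tau:\mathcal O_E\to\overline{\mathbb F}_\ell$ now gives a representation
$$\bar\rho_\tau:G_F\to GSp_{2h}(\overline{\mathbb F}_\ell)$$
with cyclotomic multiplier. By Theorem 6.1, these are irreducible and pairwise nonisomorphic on every open subgroup of bounded index.

Their projectivizations are also pairwise nonconjugate on such subgroups. Indeed, a conjugacy would give $\bar\rho_{\tau'}\cong\bar\rho_\tau\otimes\varepsilon$, and $\varepsilon^{2h}=1$ by comparison of determinants. The two representations would then be isomorphic on $\ker\varepsilon$, which has bounded index.

*Step 1. The projective image $\Gamma_\tau$ of $\bar\rho_\tau$ does not have property (i) of Theorem 6.2.*

Suppose that it lies in the image of such a subgroup $H$. By Bézout's theorem, $H$ has a bounded number of components. Hence $H^\circ$ acts irreducibly.

Let $b\in H$ be the semisimple part of $q^{-1/2}\bar\rho_\tau(\mathrm{Frob}_w)$, and let $\mathbb T\subset Sp_{2h}$ be a maximal torus containing $b$. Assume that $\mathbb T\not\subset H$. Then an equation of $H$ restricts to a nonzero Laurent polynomial on $\mathbb T$, of bounded degree, which vanishes on the group $H\cap\mathbb T$. By linear independence of characters, two of its monomials agree on that group. So a nontrivial character with bounded exponents kills $b$.

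It follows that $\beta^a\equiv1$ modulo a prime above $\ell$, for a bounded vector $a\ne0$. But for a bounded $c$, the number $q^c(\beta^a-1)$ is a nonzero algebraic integer of bounded degree whose conjugates have modulus at most $2q^c$. Its norm is not divisible by $\ell$ when $\gamma$ is large. This contradiction shows that $\mathbb T\subset H^\circ$.

The group $H^\circ$ is therefore generated by $\mathbb T$ and the root subgroups belonging to a set of roots $\Psi$. As $\ell>2$, the set $\Psi$ is closed. By irreducibility, any two weights of the standard representation are joined by a chain of weights with successive differences in $\Psi$. In type $C_h$, the roots are exactly the differences of distinct weights of that representation. Induction along the chains shows that $\Psi$ contains every root. Thus $H=Sp_{2h}$, a contradiction.

*Step 2. If $\lambda=\ker\tau$ and $k_\lambda=\mathcal O_E/\lambda$, then $\Gamma_\tau\supset PSp_{2h}(k_\lambda)$.*

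By Step 1, property (ii) holds for some field $\mathbb F$. Let $\phi$ be the $|\mathbb F|$-th power map. The projectivizations of $\bar\rho_\tau$ and $\bar\rho_{\phi\circ\tau}$ are conjugate, so $\phi\circ\tau=\tau$. This means that $k_\lambda\subset\mathbb F$. Since $\Gamma_\tau\subset PGSp_{2h}(k_\lambda)$, comparison of orders gives $\mathbb F=k_\lambda$. Then $\Gamma_\tau$ has index at most $2$ in $PGSp_{2h}(k_\lambda)$, which proves the claim.

*Step 3. The factors are independent.*

A subgroup of $G_F$ of index at most $2^e$ maps into $\prod_\lambda PSp_{2h}(k_\lambda)$ and onto each factor. These factors are nonabelian simple groups. If the map were not surjective, two of its components would differ by an isomorphism $PSp_{2h}(k_\lambda)\cong PSp_{2h}(k_{\lambda'})$ with $\lambda\ne\lambda'$.

Such an isomorphism is a field isomorphism followed by conjugation in $PGSp_{2h}$ [St2]. Two distinct $\bar\rho_\tau$ would then have conjugate projectivizations on this subgroup, which we have excluded.

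Hence $\bar\rho_\ell(G_F')\subset\prod Sp_{2h}(k_\lambda)$ surjects onto the quotient by the center. The product is perfect, so the inclusion is an equality.

Finally, for $\ell\ge5$ unramified in $E$, a closed subgroup of $Sp_{2h}(\mathcal O_E\otimes\mathbb Z_\ell)$ which is surjective modulo $\ell$ is the whole group. This is Serre's lifting lemma [Se, IV, 3.4], in the form of [BGK, Lemma 6.20]; see also [HR, §2]. It gives the second equality. ∎

**Theorem 6.4.** *After increasing $\kappa$, the two equalities of Proposition 6.3 hold for every $A/F$ satisfying (1.1) and every $\ell>\mathrm{ht}(A)^\kappa$.*

*Proof.* By Theorem 5.6 and Proposition 6.3, they hold over $F_3$. The group $G_F$ acts on each $T_\lambda$ by similitudes, so its commutators lie in the symplectic group. The equalities therefore hold over $F$ too. ∎

**Theorem 6.5.** *If $A/F$ satisfies (1.1), then $G_\ell^{alg}=(\mathbb G_m\cdot L(A))_{\mathbb Q_\ell}$ for every $\ell$. For $\ell>\mathrm{ht}(A)^\kappa$, its derived group is $\prod_{\lambda|\ell}R_{E_\lambda/\mathbb Q_\ell}(Sp_{2h})$.*

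*Proof.* The Galois group acts by $D$-linear symplectic similitudes. So $G_\ell^{alg}$ lies in the connected group $(\mathbb G_m\cdot L(A))_{\mathbb Q_\ell}=MT(A)_{\mathbb Q_\ell}$.

For $\ell>\mathrm{ht}(A)^\kappa$, Theorem 6.4 shows that $G_\ell^{alg}$ contains $L(A)_{\mathbb Q_\ell}=\prod R_{E_\lambda/\mathbb Q_\ell}(Sp_{2h})$. The multiplier has infinite image, so $G_\ell^{alg}=MT(A)_{\mathbb Q_\ell}$. By [LP1, Theorem 4.3], equality of the ranks for one prime implies $(G_\ell^{alg})^\circ=MT(A)_{\mathbb Q_\ell}$ for all primes. ∎

## 7. Applications to the conjectures of Mumford-Tate, Tate and Lang

**Theorem 7.1.** *Let $A/F$ satisfy (1.1). Then $G_\ell^{alg}=MT(A)_{\mathbb Q_\ell}$ and $\rho_\ell(G_F)$ is open in $MT(A)(\mathbb Q_\ell)$, for every $\ell$. The Tate conjecture holds for all powers of $A$. For $\ell\gg0$, the group $\rho_\ell(G_F)$ contains all homotheties of $T_\ell(A)$.*

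*Proof.* The first assertion is Theorem 6.5, and the image is open in $G_\ell^{alg}(\mathbb Q_\ell)$ by [Bo]. The Tate classes on powers of $A$ are therefore spanned by Hodge classes. Since $H(A)=L(A)$ and $A$ is not of type III, the Hodge classes are generated by divisor classes [Mu, Theorem 3.1]. The last assertion is Lang's conjecture, which follows from the Mumford-Tate conjecture [Wi]. ∎

We end with abelian varieties of arbitrary type. Recall that every ideal of $\mathfrak h=\mathrm{Lie}\,H(A)$ is a rational Hodge structure. Simple ideals are understood to be nonabelian and simple over $\mathbb Q$.

**Theorem 7.2.** *Fix $F$ and $g$, and consider the $g$-dimensional abelian varieties $A/F$ with connected $G_\ell^{alg}$ which violate the Mumford-Tate conjecture.*

(i) *Those for which $\mathfrak h$ is simple form a sparse set.*

(ii) *There is $\kappa=\kappa(g,F)$ such that for each $T\ge2$ there is a list of at most $T^\kappa$ Hodge structures with the following property: for every such $A$ with $\mathrm{ht}(A)\le T$, some simple ideal of $\mathfrak h$ is isomorphic to a member of the list.*

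*Proof.* Carry out the construction of section 5 with $\mathcal P$ the set of primes which split completely in $F$. The Frobenius element defining $\pi$ then fixes the normal closure of $F$.

We first show that $\pi$ preserves each simple factor of $\bar{\mathfrak x}$ and acts on it by an inner automorphism. Over $\overline{\mathbb Q}$, the variety $X$ is isomorphic to a product of conjugates $A_1^\sigma$, all defined over that normal closure. The two resulting actions of the Frobenius element on $V_3(X)$ differ by an automorphism of $X_{\overline{\mathbb Q}}$, which commutes with $\mathfrak x$. By connectedness and Deligne's inclusion, the Frobenius element acts on $V_3(A_1^\sigma)$ through $MT(A_1^\sigma)(\mathbb Q_3)$. Every simple factor of $\bar{\mathfrak x}$ is a quotient of the Lie algebra of one of these groups, and the claim follows.

Let $\mathfrak l$ be a simple ideal of $\mathfrak h$, and let $\mathfrak l_1$ be the simple ideal of $\mathfrak x$ which maps isomorphically onto it. A semisimple inner automorphism fixes a Cartan subalgebra pointwise. So if $\mathfrak l_1\subset\mathfrak m$, then by (5.4) the Lie algebra of $G_3^{alg}$, over $\overline{\mathbb Q}_3$, contains a Cartan subalgebra of $\bar{\mathfrak l}$.

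The connected centers of $(G_3^{alg})^\circ$ and $MT(A)_{\mathbb Q_3}$ coincide [Va, Theorem 1.3.1]. Hence, if $\mathfrak l_1\subset\mathfrak m$ for every $\mathfrak l$, the two groups have equal rank and the conjecture holds by [LP1, Theorem 4.3]. A counterexample must therefore have an ideal $\mathfrak l$ with $\mathfrak l_1\cap\mathfrak m=0$.

If $\mathfrak h$ is simple, then $\mathfrak n$ commutes with this $\mathfrak l_1$, so $\mathrm{pr}(\mathfrak n)\ne\mathfrak h$. By Lemma 5.3, $A/F$ is $T$-exceptional. Lemma 5.2 gives (i).

In general, let $\mathfrak x_Y$ be the Lie algebra of the generic Mumford-Tate group of $Y$. The irreducible Hodge structure $\mathfrak l\cong\mathfrak l_1$ embeds in the fiber at $x$ of the variation $\mathfrak x_Y/\mathfrak m$. Since $\mathfrak m$ is an ideal, this variation has finite monodromy, so all its fibers are isomorphic. Its rank is bounded, so each $Y$ contributes boundedly many irreducible Hodge structures. The number of varieties $Y$ is moderate, which proves (ii). ∎
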